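\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}\newcommand{\FF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\ff}{\mathfrak{f}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\ct}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\per}{per}
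\DeclareMathOperator*{\Res}{Res}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[On zeta elements and non-critical values]
{On zeta elements and non-critical values for Tate motives over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Atsuta constructed a zeta element for the cyclotomic tower of an abelian
CM-extension which interpolates the critical $L$-values at positive integers.
We extend it to both parities and to all Tate twists. Provided that certain
$p$-adic regulators do not vanish, we prove that it also interpolates the
non-critical leading terms of the Dedekind zeta functions of the CM-fields in
the tower. The $p$-part of Lichtenbaum's conjecture for these fields follows.
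The main step is an unconditional $p$-adic analogue of Borel's product formula
for an arbitrary CM-field, which generalizes Colmez's residue formula.
\end{abstract}
\maketitle

\section{Introduction}

Kato's generalized Iwasawa main conjecture \cite{Kato} predicts that the
leading terms of an $L$-function at all integers are specializations of a
single basis of a determinant module over an Iwasawa algebra. This basis is
called the zeta element. For Tate motives over a totally real field, Atsuta
\cite[Theorem 1.1]{At} constructed such a basis when $p$ is unramified. He used
the results of Dasgupta--Kakde--Silliman \cite{DKS} and
Atsuta--Dainobu--Kataoka \cite{ADK}, and a strategy of Burns--Sano \cite{BS}.
His interpolation formula concerns the values at $s=j\geq1$ for characters of
sign $(-1)^j$. These values are critical, so no regulator occurs in them.

The subject of this paper is the interpolation of the non-critical values.
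Since the work of Perrin-Riou \cite{PR}, this problem is known to be governed by
the $p$-adic Beilinson conjecture, which compares a $p$-adic $L$-value divided by
a $p$-adic regulator with the analogous complex quotient. For the case of number
fields, see Besser--Buckingham--de Jeu--Roblot \cite{BBJR} and Nickel \cite{Ni}.
The comparison is known for Dirichlet characters, by Coleman's formula \cite{Co}
and the theory of cyclotomic elements. At $s=1$ it is known for Dedekind zeta
functions, by Colmez \cite{Cz}. At $s\geq2$ it has, to our knowledge, remained
open even for the zeta function of a totally real non-Galois cubic field.

We prove that, for Dedekind zeta functions of CM-fields, the comparison follows
from the non-vanishing of the $p$-adic regulators alone (Theorem
\ref{thm:borel}). From this we obtain the non-critical interpolation property of
the zeta element (Theorem \ref{thm:main}).

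\subsection{Main results}

We fix a prime $p$ and an isomorphism $\C\simeq\C_p$. In all statements about
zeta elements, $p$ is odd. Our notation follows \cite{At}. Let $K/k$ be a finite
abelian extension with $k$ totally real and $K$ a CM-field. Put $r_k=[k:\Q]$,
$K_\infty=K(\mu_{p^\infty})$ and $\Lambda=\Z_p[[\Gal(K_\infty/k)]]$. Let
$\Omega(K_\infty/k)$ be the set of CM-fields $L\subset K_\infty$ which are finite
over $k$, and put $\GG_L=\Gal(L/k)$. Let $c$ be the complex conjugation and
$\varepsilon_j=(1+(-1)^jc)/2$. Let $S$ be a finite set of places of $k$
containing the infinite places, the $p$-adic primes and the primes ramified in
$K$. For $j\in\Z$ put $X_L(j)=\bigoplus_{\iota:L\hookrightarrow\C}\Z_p(j)$ and
\[
\Xi_{L/k,S}(j)=\Det^{-1}_{\Z_p[\GG_L]}\RG(G_{L,S},\Z_p(1-j))\otimes
\Det^{-1}_{\Z_p[\GG_L]}(\varepsilon_jX_L(-j)).
\]
Let $\Xi_{K_\infty/k,S}(j)$ be the projective limit over $L$. For $j\neq0,1$, we
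recall in \S\ref{s:coh} the period regulator isomorphism
\[
\vartheta^j_{L/k,S}:\C_p\otimes\Xi_{L/k,S}(j)\xrightarrow{\sim}\C_p[\GG_L].
\]
Let $\Theta^*_{L/k,S}(j)^\#\in\C[\GG_L]^\times$ be the element whose value at a
character $\psi$ is the leading term $L_S^*(\psi^{-1},j)$.

For a CM-field $L$ and $i\geq1$, let $R_{i,\infty}(L)$ and $R_{i,p}(L)$ be the
complex and the $p$-adic regulator of $K_{2i-1}(\OO_L)$ (see \S\ref{ss:reg}).
We consider the condition
\[
(\mathrm N_n)\qquad R_{i,p}(L)\neq0\quad\text{for }1\leq i\leq n.
\]
It is expected to hold always. The case $i=1$ is Leopoldt's conjecture, and the
case $i\geq2$ is Schneider's conjecture $H^2(G_{L,S},\Q_p(1-i))=0$ \cite{Sc}.

\begin{thm}\label{thm:main}
Assume that $p$ is unramified in $K/\Q$. There is a unique family of
$\Lambda$-bases
\[
Z^j\in\Xi_{K_\infty/k,S}(j)\qquad(j\in\Z),
\]
compatible with the twist maps, which has the following properties. For
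$L\in\Omega(K_\infty/k)$ and $j\neq0,1$, put $n=\max(j,1-j)$ and define
$u^j_L\in\C_p[\GG_L]^\times$ by
\[
\vartheta^j_{L/k,S}(Z^j)=u^j_L\cdot
\bigl((-1)^{r_k(j-1)}\varepsilon_j+\varepsilon_{j-1}\bigr)\cdot
\Theta^*_{L/k,S}(j)^\#.
\]
\begin{itemize}
\item[(1)] We have $\varepsilon_nu^j_L=\varepsilon_n$. For every $j\geq1$, the
component $\varepsilon_jZ^j$ is the zeta element of \cite[Theorem 1.1]{At}.
\item[(2)] If $L$ satisfies $(\mathrm N_n)$, then $\prod_\psi\psi(u^j_L)=1$,
where $\psi$ runs over all characters of $\GG_L$.
\item[(3)] If moreover $L$ contains a totally imaginary quadratic extension of
$k$, then the product of $\psi(u_L^j)$ over each $\Gal(\overline\Q/\Q)$-orbit of
characters is $1$. In particular, $u^j_L=1$ if $\GG_L$ has exponent two and $L$
satisfies $(\mathrm N_n)$.
\end{itemize}
For the components $\varepsilon_{j-1}Z^j$ and $\varepsilon_{j-1}u^j_L$, these
statements hold with no assumption on the ramification of $p$.
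\end{thm}

Claim (1) is the critical case, and is due to Atsuta. The new claims are (2) and
(3). Claim (2) says that the norm of the zeta element recovers $\zeta^*_{L,S}(j)$,
for negative as well as positive $j$. In \S\ref{s:example} we give a non-abelian
field satisfying $(\mathrm N_n)$ for all $n$.

\begin{cor}\label{cor:TNC}
Let $p$ be odd, let $n\geq2$, and let $L$ be a CM-field which is unramified at
$p$ and satisfies $(\mathrm N_n)$.
\begin{itemize}
\item[(i)] The $p$-part of the Tamagawa number conjecture holds for
$\zeta_L(s)$ at $s=n$ and $s=1-n$. That is, at $s=1-n$, the $p$-part of
Lichtenbaum's conjecture holds.
\item[(ii)] If $L/k$ is abelian of exponent two and $k$ is totally real, the
$p$-part of the equivariant Tamagawa number conjecture holds for $L/k$ at $s=n$
and $s=1-n$.
\end{itemize}
\end{cor}

The earlier results of this kind that we know concern abelian extensions of
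$\Q$ \cite{BG,HK03} and of imaginary quadratic fields \cite{JL}.

We now state the second main result. Let $L$ be any CM-field, $F$ its maximal
real subfield, and $\chi$ the quadratic character of $L/F$. We write $L^{(p)}$
for a complex $L$-function without its Euler factors above $p$. We write
$\cL_p(\psi,i)$ for the Deligne--Ribet value usually denoted by
$L_p(i,\psi\omega^{1-i})$. For $\psi=1$ and $i=1$, both symbols stand for the
residue.

\begin{thm}\label{thm:borel}
For every prime $p$, every CM-field $L$ and every $n\geq1$, there is
$B\in\overline\Q^\times$ such that
\[
\prod_{i=1}^nL^{(p)}(\chi^{i-1},i)=B\prod_{i=1}^nR_{i,\infty}(L)
\quad\text{and}\quad
\prod_{i=1}^n\cL_p(\chi^{i-1},i)=B\prod_{i=1}^nR_{i,p}(L).
\]
Consequently, if $L$ satisfies $(\mathrm N_{n-1})$, then
\begin{equation}\label{eq:beil}
\cL_p(\chi^{n-1},n)=L^{(p)}(\chi^{n-1},n)\cdot
\frac{R_{n,p}(L)}{R_{n,\infty}(L)}.
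\end{equation}
\end{thm}

The first equality goes back to Borel \cite{Bo}. The point is that the second
holds with the same $B$. The case $n=1$ is Colmez's formula. For $n=2$, the
identity \eqref{eq:beil} needs only Leopoldt's conjecture for $F$, so it holds,
for example, for every quartic CM-field and every $p$.

Like Borel, we use the unit group of a division algebra. We let it act on a cone
of positive Hermitian elements and study the zeta function of this cone. That
function is a sum of products of Hecke $L$-functions (\S\ref{s:herm}). On the
other hand, its complex and $p$-adic residues are the complex and the $p$-adic
integral of one invariant form over one cycle (\S\ref{s:res}). Cone
decompositions of zeta functions are due to Shintani \cite{Sh}, and their use to
compute a $p$-adic residue is due to Colmez \cite{Cz}. The complex theory of zeta
functions of self-dual cones is developed in \cite{SO}, and Euler product
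expressions for prehomogeneous zeta functions are given in \cite{Sa}.

\begin{rem}
Kato's conjecture predicts $u^j_L=1$ for all $L$, and we do not prove this. For a
character which is not $\Q$-valued, it would imply Gross's rationality conjecture
for that character, whereas our residues see only $1$ and $\chi$. We also do not
remove $(\mathrm N_n)$, which is used to divide by the $p$-adic regulators.
\end{rem}

\section{Preliminary}

\subsection{Invariant forms}\label{ss:forms}

We use three kinds of de Rham complexes $\Omega^\bullet$: polynomial forms on a
$\Q$-vector space, smooth complex forms on a convex open subset of a real vector
space, and rigid analytic forms on an open polydisc over $\C_p$. Each is a
resolution of its field of constants $\mathbb K$. In the last two cases, the
homotopy operator of the Poincar\'e lemma is continuous for the usual Fr\'echet
topology.

Let a discrete group $\Gamma$ act on the underlying space. The morphism
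\[
(\Omega^\bullet)^\Gamma\to\RG(\Gamma,\Omega^\bullet)\simeq\RG(\Gamma,\mathbb K)
\]
attaches to a closed invariant $q$-form $\alpha$ a class
$[\alpha]\in H^q(\Gamma,\mathbb K)$. This construction takes wedge products to cup
products, commutes with equivariant pull-back, and kills differentials of
invariant forms. We write $[\alpha]_\infty$ in the smooth case and $[\alpha]_p$
in the rigid case.

\subsection{Regulators}\label{ss:reg}

For $i\geq1$, consider the form $\beta_i=a_i\tr((X^{-1}dX)^{2i-1})$ on $\GL_N$.
Here $a_1=1$, and the other $a_i\in\Q^\times$ are fixed below. We use the
following classical facts. The form $\beta_i$ is closed, bi-invariant, and
additive on block diagonal matrices. The top form
$\beta_1\wedge\dots\wedge\beta_N$ is non-zero. Since $\beta_i$ is primitive, and
transposition multiplies it by $(-1)^{i-1}$, we have
\begin{equation}\label{eq:prim}
\beta_i(XY^t)=\beta_i(X)+(-1)^{i-1}\beta_i(Y)+d\alpha
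\end{equation}
for a left invariant algebraic form $\alpha$ on $\GL_N\times\GL_N$.

Let $\GL_N(\C)$ act on the positive definite Hermitian matrices by
$X\mapsto gX\bar g^t$, and put $b_{i,\infty}=\frac12[\beta_i]_\infty$. Next, let
$\cB\subset\GL_N$ be the open polydisc $|X-1|<1$, and let $E\subset\C_p$ be
finite over $\Q_p$. The group $\cB(E)$ acts on $\cB$ by left translation. The
class $[\beta_i]_p$ is invariant under conjugation by $\GL_N(\OO_E)$, in which
$\cB(E)$ is normal of finite index. Hence it extends uniquely to
$b_{i,p}\in H^{2i-1}(\GL_N(\OO_E),\C_p)$. The pull-back of $b_{i,p}$ by a
representation depends only on its isomorphism class over $\C_p$, as one sees by
restricting to a subgroup of finite index and to a smaller polydisc.

Both classes are additive for block sums. Hence they vanish on the decomposable
elements of $H_*(\GL,\Q)$, and by the Milnor--Moore theorem they factor through
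homomorphisms
\[
r_{i,\infty}:K_{2i-1}(\C)_\Q\to\C,\qquad r_{i,p}:K_{2i-1}(\OO_E)_\Q\to\C_p.
\]
For $i=1$ these are $\log|\cdot|$ and $\log_p$.

The class $b_{i,p}$ is represented by integrating $\beta_i$ over affine
simplices. So, up to a universal rational factor, it corresponds to $\beta_i$
under Lazard's isomorphism, and $r_{i,p}$ is the $p$-adic Borel regulator of
Huber--Kings (cf.\ \cite{Ta}). By their main theorem \cite{HK11}, we can fix
$a_i$, independently of $E$, so that the composite of $r_{i,p}$ with the
Bloch--Kato exponential $E\to H^1(E,\Q_p(i))$ is the \'etale regulator. The map
$r_{i,\infty}$ is the Borel regulator attached to the same primitive element.
With our normalization it is Beilinson's regulator up to sign \cite{Bu}, and we
always use this choice of sign.

Let $L$ be a CM-field of degree $2d$, and put $U_i=K_{2i-1}(\OO_L)_\Q$. By the
theorems of Dirichlet and Borel, $d_i=\dim U_i$ equals $d-1$ for $i=1$ and $d$ for
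$i\geq2$, and $c$ acts on $U_i$ by $(-1)^{i-1}$. Choose a basis $(x_{i,b})_b$ of
$U_i$ and a CM-type $\iota_1,\dots,\iota_d$. For $v\in\{\infty,p\}$ put
\[
R_{i,v}(L)=\det\bigl(r_{i,v}(\iota_ax_{i,b})\bigr)_{1\leq a,b\leq d_i}.
\]
The same theorems give $R_{i,\infty}(L)\neq0$. The ratio
$R_{i,p}(L)/R_{i,\infty}(L)$ is independent of the choices. We have
$R_{i,p}(L)\neq0$ if and only if $(r_{i,p}\circ\iota)_\iota$ is injective on
$\C_p\otimes U_i$. Therefore $(\mathrm N_n)$ passes to CM-subfields.

\subsection{The $p$-adic $L$-values}\label{ss:Lp}

Throughout the paper we put $\kappa_\nu=(p-1)p^\nu$. Let $\psi$ be a Hecke
character of finite order of a totally real field, and let $i\geq1$. By
Deligne--Ribet \cite{DR}, the $p$-adic limit
\[
\cL_p(\psi,i)=\lim_{\nu\to\infty}
\begin{cases}
L^{(p)}(\psi,i-\kappa_\nu)&\text{if }(\psi,i)\neq(1,1),\\
-\kappa_\nu L^{(p)}(1,1-\kappa_\nu)&\text{if }(\psi,i)=(1,1)
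\end{cases}
\]
exists. If one also removes the Euler factor at a prime $v\nmid p$, the limit is
multiplied by $1-\psi(v)N(v)^{-i}$, exactly as the complex value is.

\section{Period regulator isomorphisms}\label{s:coh}

Let $L\in\Omega(K_\infty/k)$. We identify $\C_p\otimes_\Q L$ with
$\bigoplus_\iota\C_p$. Let $(e_\iota^j)_\iota$ be the standard basis of $X_L(j)$,
and put
\[
\per_j:\C_p\otimes L\xrightarrow{\sim}\C_p\otimes X_L(-j),\qquad
y\mapsto(2\pi\sqrt{-1})^j\sum_\iota\iota(y)e_\iota^{-j}.
\]
Let $n\geq2$. By Soul\'e \cite{So}, the complex $\RG(G_{L,S},\Q_p(n))$ is acyclic
outside degree one, and its $H^1$ is $\Q_p\otimes U_n$. For $v\in\{\infty,p\}$ we
therefore have $\C_p[\GG_L]$-linear maps
\[
\rho_v=(r_{n,v}\circ\iota)_\iota:\C_p\otimes H^1(G_{L,S},\Q_p(n))\to
\varepsilon_{n-1}(\C_p\otimes L).
\]
The map $\rho_\infty$ is an isomorphism, and $\rho_p$ is localization at $p$
followed by the Bloch--Kato logarithm. For a character $\psi$ of $\GG_L$ with
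$\psi(c)=(-1)^{n-1}$, let $\cR_n(\psi)$ be the determinant of
$\rho_p\rho_\infty^{-1}$ on the $\psi$-component. It is unchanged by inflation,
and
\begin{equation}\label{eq:normR}
\prod_{\psi(c)=(-1)^{n-1}}\cR_n(\psi)=R_{n,p}(L)/R_{n,\infty}(L).
\end{equation}

Let $\Delta_{L,S}(j)$ be the mapping fibre of the localization map from
$\RG(G_{L,S},\Z_p(j))$ to the local complexes at the finite places above $S$.
Global duality identifies
\begin{equation}\label{eq:dual}
\varepsilon_{j-1}\Xi_{L/k,S}(j)=
\bigl(\varepsilon_{j-1}\Det^{-1}\Delta_{L,S}(j)\bigr)^\#,
\end{equation}
compatibly with change of $L$. Here $\#$ is the involution $g\mapsto g^{-1}$.

\begin{defn}
For $j\neq0,1$, we define $\vartheta^j_{L/k,S}$ on the two components as follows.

(a) The complex $\varepsilon_j\RG(G_{L,S},\Q_p(1-j))$ is acyclic outside degree
one. We identify its $H^1$, tensored with $\C_p$, with
$\C_p\otimes\varepsilon_jX_L(-j)$ by
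\[
\per_j\circ\exp^*\quad(j\geq2),\qquad \per_j\circ\rho_\infty\quad(j<0),
\]
and apply the evaluation map. For $j\geq2$, this is
\cite[Lemma 3.4 and Definition 3.5]{At}.

(b) On the $\varepsilon_{j-1}$-component we use \eqref{eq:dual}. If $j<0$, then
$\Q_p\otimes\varepsilon_{j-1}\Delta_{L,S}(j)$ is acyclic, and we take the
canonical trivialization. If $j\geq2$, then
$\C_p\otimes\varepsilon_{j-1}\Delta_{L,S}(j)$ is represented by the map $\rho_p$
placed in degrees one and two. We trivialize its determinant by the isomorphism
$\rho_\infty$ between the two terms.
\end{defn}

The twist maps on the $\varepsilon_j$-components are given by the formulas of
\cite[Appendix A]{At}, which make sense for all integers. On the
$\varepsilon_{j-1}$-components we use \eqref{eq:dual} and the twist maps of
$\Delta_{K_\infty,S}(j)$.

Finally, we recall Perrin-Riou's explicit reciprocity law in rank one (see
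\cite[Appendix B]{LZ}). Put $\Gamma^*(j)=(j-1)!$ for $j\geq1$ and
$\Gamma^*(j)=(-1)^j/(-j)!$ for $j\leq0$. Write $\ell_j=\exp^*$ for $j\geq2$, and
let $\ell_j$ be the Bloch--Kato logarithm for $j<0$.

\begin{thm}\label{thm:PR}
Let $\eta$ be a character of $G_{\Q_p}$ of finite order and conductor $p^f$. Let
$x$ be a class in the cyclotomic Iwasawa cohomology of $\eta(1)$, and let
$x_j\in H^1(\Q_p,\eta(1-j))$ be its twists. Then the function
\[
j\mapsto\Gamma^*(j)\,p^{fj}\,
\frac{1-\alpha p^{j-1}}{1-\alpha^{-1}p^{-j}}\,\ell_j(x_j)\in
D_{\mathrm{dR}}(\eta)\qquad(j\neq0,1)
\]
is given by the $j$-th moments of a bounded measure on $\Z_p^\times$. Here
$\alpha$ is the value of $\eta$ at the geometric Frobenius if $f=0$, and the
fraction is omitted if $f>0$.
\end{thm}

The sign of $\exp^*$ depends on conventions, and we take the one for which this
formula holds. The other choice multiplies the zeta element of \cite{At} by
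$(-1)^{r_k}$.

\section{A residue formula for cones}\label{s:res}

\subsection{Statement}

Let $V$ be a $\Q$-vector space of dimension $m$, let $M\subset V$ be a lattice,
and let $A=x_0+M$ with $x_0\in V$. Let $dx$ be a top form for which $M$ has
covolume one. Let $C\subset V_\R\setminus\{0\}$ be a non-empty open convex cone.
Let $P$ be a rational homogeneous polynomial of degree $e\geq1$, positive on $C$,
such that $n=m/e$ is an integer. Let $\Gamma\subset\SL(M)$ be a subgroup
preserving $A$, $C$ and $P$. We assume the following.
\begin{itemize}
\item[(C1)] There is a $\Gamma$-stable fan $\FF$ of rational simplicial cones,
with union $C\cup\{0\}$ and locally finite in $C$. The group $\Gamma$ acts freely
on its non-zero cones, with finitely many orbits.
\item[(C2)] We have $|P-1|<1$ on an open polydisc $\DD\subset V_{\C_p}$ with
centre $x_0$ and radius greater than $1$ in the coordinates given by $M$.
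\end{itemize}
The group $\Gamma$ then acts on $\DD$. Let $\mathsf E$ be the Euler vector field
of $V$, and put
\[
\zeta_A(s)=\sum_{x\in\Gamma\backslash(A\cap C)}P(x)^{-s},\qquad
\eta_s=P^{-s}\,(\mathsf E\ct dx).
\]
Since $d\eta_s=(m-es)P^{-s}dx$, the form $\eta_n$ is closed. It is
$\Gamma$-invariant on both $C$ and $\DD$.

\begin{thm}\label{thm:res}
The function $\zeta_A$ continues meromorphically to $\C$ and takes rational
values at the non-positive integers. There is $z\in H_{m-1}(\Gamma,\Z)$ such that
\[
\Res_{s=n}\zeta_A(s)=\frac1e\langle[\eta_n]_\infty,z\rangle,\qquad
\lim_{\nu\to\infty}\bigl(-\kappa_\nu\,\zeta_A(n-\kappa_\nu)\bigr)
=\frac1e\langle[\eta_n]_p,z\rangle,
\]
where the limit is $p$-adic.
\end{thm}

\subsection{Systems of primitives}

We identify a cone $\sigma\in\FF$ with the set of its primitive generators in
$M$, so that the zero cone is $\emptyset$. We put
$\square_\sigma=\{\sum_{v\in\sigma}t_vv\mid0<t_v\leq1\}$ and $\N=\Z_{\geq0}$.

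\begin{defn}
A \emph{system} for a $\Gamma$-invariant function $f$ is a family of functions
$H=(H_\sigma)_{\sigma\in\FF}$ such that
\[
H_\emptyset=f,\qquad-\partial_vH_\sigma=H_{\sigma\setminus v}\quad(v\in\sigma),
\qquad H_{\gamma\sigma}(\gamma x)=H_\sigma(x)\quad(\gamma\in\Gamma).
\]
If all $H_\sigma$ are polynomials, we put
$h_\sigma=\prod_{v\in\sigma}\frac{\partial_v}{\exp(\partial_v)-1}H_\sigma$ and
\[
\Sigma(H)=\sum_{\substack{\sigma\in\Gamma\backslash\FF\\ \sigma\neq\emptyset}}\
\sum_{x\in A\cap\square_\sigma}h_\sigma(x),\qquad
I(H)=\sum_{\substack{\sigma\in\Gamma\backslash\FF\\ \#\sigma=m}}
\vol(\square_\sigma)H_\sigma(0).
\]
\end{defn}

These Todd operators are familiar from Euler--Maclaurin formulas for polytopes
(cf.\ \cite{BV}). It follows from the definition that
\begin{equation}\label{eq:diff}
h_\sigma(x)-h_\sigma(x+v)=h_{\sigma\setminus v}(x)\qquad(v\in\sigma),
\end{equation}
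and that $\vol(\square_\sigma)H_\sigma(0)=\int_{\square_\sigma}h_\sigma\,dx$ if
$\#\sigma=m$.

\begin{lem}\label{lem:exist}
There is a continuous linear map $f\mapsto H(f)$ which attaches to each
$f\in\OO(\DD)^\Gamma$ a system in $\OO(\DD)$, and which takes rational
polynomials to systems of rational polynomials. If $f$ runs over a bounded set of
polynomials in $\OO(\DD)^\Gamma$, then $\Sigma(H(f))$ is $p$-adically bounded.
\end{lem}

\begin{proof}
We proceed by induction on $\#\sigma$. Let $\sigma$ represent an orbit, and choose
a basis of $M$ whose first $\#\sigma$ vectors span $\Q\sigma$. The required
equations prescribe the differential of $H_\sigma$ along $\Q\sigma$. It is closed,
since
$\partial_wH_{\sigma\setminus v}=-H_{\sigma\setminus\{v,w\}}
=\partial_vH_{\sigma\setminus w}$.
Let $H_\sigma$ be its primitive which vanishes where the first $\#\sigma$
coordinates of $x-x_0$ vanish. As $\Gamma$ acts freely, we can extend this choice
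equivariantly to the orbit.

For the last claim, note that $A$ lies in the closed unit polydisc with centre
$x_0$. There, the operators $\partial_v^a/a!$ with $v\in M$ have norm at most one,
and the Bernoulli numbers have absolute value at most $p$.
\end{proof}

\begin{lem}\label{lem:indep}
For a system $H$ of complex polynomials, $\Sigma(H)-I(H)$ depends only on
$H_\emptyset$.
\end{lem}

\begin{proof}
Suppose $H_\emptyset=0$. We show that $\Sigma(H)=I(H)$. Let $\tau$ be a cone of
least dimension with $H_\tau\neq0$. Then $H_\tau$ is a polynomial on $V/\Q\tau$. By
successive integration, we find polynomials $H'_\sigma$ on $V/\Q\tau$, for
$\sigma\supset\tau$, such that $H'_\tau=H_\tau$ and
$-\partial_vH'_\sigma=H'_{\sigma\setminus v}$ for $v\in\sigma\setminus\tau$. Put
$H'_\sigma=0$ for $\sigma\not\supset\tau$. The sum $H''$ of the
$\Gamma$-translates of $H'$ is a system for $0$. Subtracting it from $H$ kills
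the orbit of $\tau$, and does not affect the other cones of dimension at most
$\#\tau$. By induction, it suffices to treat $H''$.

Define $h'_\sigma$ from $H'_\sigma$ as above, and put
\[
g(y)=\sum_{\sigma\supset\tau}\ \sum_{x\in(y+M)\cap\square_\sigma}h'_\sigma(x)
\qquad(y\in V_\R).
\]
This function is $M$-periodic, its value at $x_0$ is $\Sigma(H'')$, and its mean
value is $I(H'')$. So it is enough to prove that $g$ is a polynomial.

For $\sigma\supset\tau$ and $x\in V_\R/\Z\tau$, let $[x,\sigma]$ be the indicator
function of $x+\N\sigma$ on $V_\R/\Z\tau$. We claim that all linear relations
among these functions follow from
\[
[x,\sigma]-[x+v,\sigma]=[x,\sigma\setminus v]\qquad(v\in\sigma\setminus\tau).
\]
Indeed, applying these from large cones to small ones, we transform any relation
into one in which the points attached to the same $\sigma$ are incongruent modulo
$\Z\sigma$. If a term remains, take one, say $[x,\sigma]$, with $\sigma$ maximal.
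For large $a\in\N$ it is the only term which is non-zero at
$x+a\sum_{v\in\sigma}v$. This is a contradiction.

By the claim and \eqref{eq:diff}, the rule $[x,\sigma]\mapsto h'_\sigma(x)$
defines a linear form $\lambda$ on the span of these functions. Since $C$ is
open, the cones $\sigma\supset\tau$ project to a complete fan in $V_\R/\R\tau$.
Hence the $[x,\sigma]$ with $\sigma\supset\tau$ and
$x\in(y+M)\cap\square_\sigma$ add up to the indicator function of
$(y+M)/\Z\tau$, and $g(y)$ is the value of $\lambda$ on it. We can also compute
this value by translating the decomposition for $y=0$. This gives
$g(y)=\sum_{\sigma\supset\tau}\sum_{x\in M\cap\square_\sigma}h'_\sigma(x+y)$,
which is a polynomial.
\end{proof}

For $\operatorname{Re}s>n$, the integrals
\[
H^s_\sigma(x)=\int_{\R_{>0}^\sigma}P\Bigl(x+\sum_{v\in\sigma}t_vv\Bigr)^{-s}dt
\qquad(x\in C)
\]
form a system $H^s$ for $P^{-s}$ on $C$. The function $H^s_\sigma$ is homogeneous
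of degree $\#\sigma-es$.

\begin{lem}\label{lem:value}
The functions $H^s_\sigma$ and $\zeta_A(s)$ continue meromorphically in $s$, and
the following hold.
\begin{itemize}
\item[(1)] Let $l\in\N$. Then $\zeta_A(-l)=\Sigma(H)-I(H)$ for every polynomial
system $H$ for $P^l$.
\item[(2)] At $s=n$, the function $H^s_\sigma$ is holomorphic if $\#\sigma<m$. If
$\#\sigma=m$, it has at most a simple pole, with residue $b_\sigma$ independent
of $x$. We have
$\Res_{s=n}\zeta_A=\sum_{\sigma\in\Gamma\backslash\FF,\,\#\sigma=m}
\vol(\square_\sigma)b_\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
On a closed subcone of $C\cup\{0\}$, the derivatives of $P^{-s}$ of order $J$ are
$O(|y|^{-e\operatorname{Re}s-J})$. Hence for $|\alpha|=J$ the integral defining
$\partial^\alpha H^s_\sigma$ is holomorphic in the region
$e\operatorname{Re}s>\#\sigma-J$. It vanishes at $s=-l$ if $J>el+m$. Euler's
identity
\[
\prod_{a=0}^{J-1}(\#\sigma-es-a)\cdot H^s_\sigma(x)
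=\sum_{|\alpha|=J}\frac{J!}{\alpha!}\,x^\alpha\partial^\alpha H^s_\sigma(x)
\]
gives the continuation, and also the claims about $H^s_\sigma$ in (2). The product
on the left has only simple zeros, so $H^s_\sigma$ is holomorphic at $s=-l$. Its
value there has vanishing derivatives of high order. Thus $H^{-l}$ is a polynomial
system for $P^l$. Moreover $I(H^{-l})=0$ by homogeneity.

Let $T_{\sigma,J}$ be the part of order less than $J$ of
$\prod_{v\in\sigma}\partial_v/(\exp(\partial_v)-1)$. The linear form
\[
f\mapsto f(y)-\int_{[0,1]^\sigma}(T_{\sigma,J}f)\Bigl(y+\sum t_vv\Bigr)dt
\]
kills the polynomials of degree less than $J$. By Taylor's formula, its value on
$P^{-s}$ is $O(|y|^{-e\operatorname{Re}s-J})$. Now $A\cap C$ is the disjoint union
of the sets $x+\N\sigma$ with $\sigma\neq\emptyset$ and
$x\in A\cap\square_\sigma$. Summing over $y$ in these sets, we see that
\[
\zeta_A(s)-\sum_{\substack{\sigma\in\Gamma\backslash\FF\\ \sigma\neq\emptyset}}\
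\sum_{x\in A\cap\square_\sigma}(T_{\sigma,J}H^s_\sigma)(x)
\]
is holomorphic for $e\operatorname{Re}s>m-J$, and vanishes at $s=-l$ if
$J>el+m$. Therefore $\zeta_A(-l)=\Sigma(H^{-l})-I(H^{-l})$, and (1) follows from
Lemma \ref{lem:indep}. The formula for the residue also follows, because
$\#(A\cap\square_\sigma)=\vol(\square_\sigma)$ when $\#\sigma=m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:res}}

The first assertion follows from Lemmas \ref{lem:exist} and \ref{lem:value}.

The fan $\FF$ triangulates the contractible manifold $C/\R_{>0}$. Hence its
oriented chain complex $\mathcal C_\bullet$ is a finite free resolution of $\Z$
over $\Z[\Gamma]$. The total complex of
$\Hom_\Gamma(\mathcal C_q,\Omega^\bullet)$, with differential
$\delta+(-1)^qd$, computes $H^*(\Gamma,\mathbb K)$.

Let $H$ be a system for $P^{-s}$. For an oriented simplex
$\sigma=(v_0,\dots,v_q)$, put
\[
\omega^q(\sigma)=H_\sigma\cdot(v_0\ct\cdots\ct v_q\ct dx)\in\Omega^{m-1-q}.
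\]
The equations of a system say that $d\omega^0=-P^{-s}dx$ and
$d\omega^q=-\delta\omega^{q-1}$. Therefore
\[
\mathbf c(H)=\eta_s+(m-es)\sum_{q=0}^{m-1}(-1)^{q(q+1)/2}\omega^q
\]
is a cocycle of total degree $m-1$. Here $\eta_s$ is viewed as a constant
$0$-cochain.

Let $z$ be the sum of the top simplices modulo $\Gamma$, oriented so that
$(-1)^{m(m-1)/2}\omega^{m-1}(\sigma)=\vol(\square_\sigma)H_\sigma$. These
orientations are coherent and $\Gamma\subset\SL(M)$, so $z$ is a cycle. Write
$\langle\mathbf c\rangle$ for the value on $z$ of the class of a cocycle
$\mathbf c$. It is computed by finitely many applications of $\delta$ and of the
Poincar\'e homotopy. Hence it is continuous in $\mathbf c$, both on $C$ and on
$\DD$.

First we work on $C$, with real $s>n$. Dilation by $2$ commutes with $\Gamma$ and
acts trivially on $H^*(\Gamma,\C)$, but it multiplies $\mathbf c(H^s)$ by
$2^{m-es}\neq1$. Thus $\langle\mathbf c(H^s)\rangle=0$. Letting $s\to n$ and using
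Lemma \ref{lem:value} (2), we obtain
\[
0=\langle[\eta_n]_\infty,z\rangle-e\Res_{s=n}\zeta_A(s).
\]

Next take $s=n-\kappa_\nu\leq0$, and let $H_\nu=H(P^{\kappa_\nu-n})$ be the system
of Lemma \ref{lem:exist}. The cocycle $\mathbf c(H_\nu)$ consists of polynomial
forms. For these, restriction to the fixed point $0\in V$ is a
$\Gamma$-equivariant retraction $\Omega^\bullet\to\Q$. Hence
$\langle\mathbf c(H_\nu)\rangle=e\kappa_\nu I(H_\nu)$, and Lemma \ref{lem:value}
(1) gives
\[
-\kappa_\nu\zeta_A(n-\kappa_\nu)=-\kappa_\nu\Sigma(H_\nu)
+\frac1e\langle\mathbf c(H_\nu)\rangle.
\]
The last term may also be computed on $\DD$. By (C2),
$P^{\kappa_\nu-n}\to P^{-n}$ in $\OO(\DD)$. By Lemma \ref{lem:exist}, the systems
$H_\nu$ converge and $\Sigma(H_\nu)$ is bounded. Since $\kappa_\nu\to0$, the first
term tends to $0$ and $\mathbf c(H_\nu)\to\eta_n$. This completes the proof.
\qed

\section{The cone of positive Hermitian elements}\label{s:herm}

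In this section we prove Theorem \ref{thm:borel}. Let $L$, $F$, $\chi$ and $n$ be
as in that theorem, and put $d=[F:\Q]$.

\subsection{Definition of the cone}

Choose a prime of $F$ which splits in $L$. Let $D$ be the central division algebra
over $L$ with invariants $1/n$ and $-1/n$ at the two primes above it, and $0$
elsewhere. By Albert's theorem \cite[\S21]{Mu}, $D$ has a positive involution $*$
of the second kind. Put $V=\{x\in D\mid x^*=x\}$. Then $V_\R$ is a product of $d$
spaces of Hermitian $n\times n$ matrices. Let $C$ be the cone of positive definite
elements, and put $P=N_{F/\Q}\circ\Nrd$. We have $m=n^2d$ and $e=nd$.

Choose a $*$-stable $\OO_L$-order $\OO_D$, and put $M_0=\OO_D\cap V$. Let $N_0$ be
a multiple of $2p$ such that, at each prime $v\nmid N_0$ of $F$, the extension
$L/F$ is unramified and $(\OO_{D,v},*)$ is $M_n(\OO_{L,v})$ with its standard
involution. Let $N$ be a sufficiently high power of $N_0$, and put
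\[
M=NM_0,\qquad A=1+M,\qquad\Gamma=\Gamma_1\times U,
\]
where $\Gamma_1=\{g\in1+N\OO_D\mid\Nrd g=1\}$ and
$U=\OO_F^\times\cap(1+N\OO_F)$. The group $\Gamma$ is torsion-free and of finite
index in $\OO_D^\times$. It acts faithfully on $V$ by $x\mapsto gxg^*$, with
determinant one, and preserves $A$, $C$ and $P$.

Condition (C2) holds since $N$ is highly divisible by $p$. The cone $C$ is
self-adjoint and homogeneous, and $\Gamma$ is an arithmetic group of its
automorphisms. By Ash's theorem \cite[Chapter II]{AMRT}, the union of $C$ and its
rational boundary components has a $\Gamma$-admissible rational polyhedral
decomposition. As $D$ is a division algebra, the only rational point on the
boundary of $C$ is $0$. A barycentric subdivision therefore gives a fan as in
(C1). The action on non-zero cones is free because their stabilizers are finite.

\subsection{The zeta function}

Put $\ff=N\Trd(M_0)$. This ideal of $\OO_F$ has the same prime divisors as $N$. We
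write $L_N$ for an $L$-function without its Euler factors above $N$.

\begin{prop}\label{prop:euler}
There is $B_1\in\Q^\times$ such that
\[
\zeta_A(s)=B_1\sum_\theta\prod_{i=1}^nL_N(\theta\chi^{i-1},s-n+i),
\]
where $\theta$ runs over the characters of the narrow ray class group of $F$
modulo $\ff$.
\end{prop}

\begin{proof}
For totally positive $a\in F$, let $V_a$ be the $F$-variety $\Nrd x=a$ in $V$. Let
$\mu(a)$ be the number of $\Gamma_1$-orbits in $A\cap C\cap V_a(F)$. We compute it
by the standard mass formula argument.

The simply connected group $\mathbf G=\mathrm{Res}_{L/F}\SL_1(D)$ acts
transitively on $V_a$. The stabilizers are special unitary groups, so they are
also simply connected. There is a point $x\in V_a(F)\cap C$, by Landherr's
classification of Hermitian forms \cite[Chapter 10, \S6]{Sch} and the equality
$\Nrd D^\times=L^\times$. Let $\mathbf H$ be its stabilizer. The theorems of
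Kneser and Lang give $V_a(\A_f)=\mathbf G(\A_f)x$, and the Hasse principle for
$\mathbf H$ gives $V_a(F)\cap C=\mathbf G(F)x$. Strong approximation gives
$\mathbf G(\A_f)=\mathbf G(F)\mathcal K$, where $\mathcal K$ is the principal
congruence subgroup of level $N$. For these results see
\cite[Chapters 6 and 7]{PlR}.

Let $\hat A=\prod_vA_v$ be the adelic closure of $A$. We compute in two ways the
volume of
$\{g\in\mathbf H(F)\backslash\mathbf G(\A_f)\mid g^{-1}x\in\hat A\}$, using a fixed
gauge form on $\mathbf G$ and the form $dx/d\Nrd$ on $V_a$, where $dx$ is for the
moment a top form on $V$ over $F$. Since $\Gamma_1$ acts freely on $C$, we get
\[
\mu(a)\vol(\mathcal K)=\vol(\mathbf H(F)\backslash\mathbf H(\A_f))
\prod_v\alpha_v(a),\qquad\alpha_v(a)=\vol(A_v\cap V_a(F_v)).
\]
The Tamagawa number of $\mathbf H$ is $1$ \cite{Ko}. So the first factor on the
right is the inverse of the volume of the compact group $\mathbf H(F_\R)$. At a
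real place, scaling by $a^{1/n}$ carries $V_1$ to $V_a$ and multiplies the gauge
form by $a^{n-1}$. Hence this factor is a constant times $N(a)^{n-1}$, and
\[
\mu(a)=\mu(1)\,N(a)^{n-1}\prod_v\frac{\alpha_v(a)}{\alpha_v(1)},
\qquad\mu(1)\geq1.
\]

The function $\alpha_v$ is the density of the image under $\Nrd$ of the Haar
measure on $A_v$. Let $v\mid N$. We have $\Nrd(1+Ny)=1+N\Trd y+O(N^2)$. As $N$ is
highly divisible, Hensel's lemma shows that $\alpha_v$ is constant on $1+\ff_v$
and zero elsewhere.

Let $v\nmid N$, with uniformizer $\pi$ and $q=N(v)$. Since every unit of $F_v$ is
a norm from $\OO_{L,v}^\times$, the number $\alpha_v(a)$ depends only on the
valuation of $a$. With $t=q^{-s}$, we have Igusa's formula \cite{Ig}
\begin{equation}\label{eq:igusa}
J_n:=\int_{A_v}|\det x|^sdx=\prod_{i=1}^n
\frac{1-\chi(v)^{i-1}q^{-i}}{1-\chi(v)^{i-1}q^{-i}t}.
\end{equation}
For split $v$ this is the classical integral over $M_n(\OO_{F,v})$. For inert $v$,
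let $(x_{11},y)$ be the first column of $x$. We distinguish four cases: $x_{11}$
is a unit; $\pi\mid x_{11}$ and $\pi\nmid y$; $\pi\,\|\,x_{11}$ and $\pi\mid y$;
$\pi^2\mid x_{11}$ and $\pi\mid y$. Taking Schur complements, we get
\[
J_n=(1-q^{-1})J_{n-1}+q^{-1}(1-q^{2-2n})J_{n-2}
+(1-q^{-1})q^{1-2n}tJ_{n-1}+q^{-2n}t^2J_n,
\]
and the product in \eqref{eq:igusa} satisfies this recursion. Since
$J_n=(1-q^{-1})\sum_b\alpha_v(\pi^b)(t/q)^b$, we conclude that
\[
\sum_{b\geq0}q^{b(n-1)}\frac{\alpha_v(\pi^b)}{\alpha_v(1)}T^b
=\prod_{i=1}^n(1-\chi(v)^{i-1}q^{n-i}T)^{-1}.
\]

Thus $\mu(a)=0$ unless $a\in1+\ff$. In that case, $\mu(a)/\mu(1)$ is the
coefficient of the ideal $(a)$ in $\prod_iL_N(\chi^{i-1},s-n+i)$. Finally,
$\zeta_A(s)=\sum_{a\bmod U^{2n}}\mu(a)N(a)^{-s}$. The proposition follows from
orthogonality of characters.
\end{proof}

\subsection{The volume}

\begin{prop}\label{prop:vol}
For any $z\in H_{m-1}(\Gamma,\Z)$ there is $B_2\in\overline\Q$ such that
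\[
\langle[\eta_n]_v,z\rangle=B_2\prod_{i=1}^nR_{i,v}(L)
\quad\text{for both }v=\infty\text{ and }v=p.
\]
\end{prop}

\begin{proof}
Extend each $\iota_a$ in the CM-type to a homomorphism
$\phi_a:D\to M_n(\overline\Q)$. These maps identify $V_{\overline\Q}$ with
$M_n(\overline\Q)^d$. Put $\beta_{i,a}=\phi_a^*\beta_i$. This is a closed
$\Gamma$-invariant form on $\{P\neq0\}$, and it is unchanged if $\phi_a$ is
replaced by a conjugate. By \S\ref{ss:forms}, $P^{-n}dx$ is an algebraic multiple
of the wedge product of all the $\beta_{i,a}$ with $i\leq n$.

We have $\sum_a\beta_{1,a}=d\log P$ and $\mathsf E\ct\beta_{1,a}=n$, while
$\mathsf E\ct\beta_{i,a}=0$ for $i\geq2$. Hence
\[
\eta_n=B_3\bigwedge_{i=1}^n\bigwedge_{a=1}^{d_i}\beta_{i,a}+d\log P\wedge\eta'
\]
with $B_3\in\overline\Q$ and a closed invariant form $\eta'$. The last term has
class zero, since $\log P$ is an invariant function on both $C$ and $\DD$.

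The $\OO_L$-module $\OO_D$ is projective. So left multiplication gives a
homomorphism $\Gamma\to\GL(\OO_L)$, and hence a map $H_{2i-1}(\Gamma,\Q)\to U_i$.
Let $\xi_i\in H^{2i-1}(\Gamma,U_i)$ be $1/n$ times this map. If $\phi$ is an
$n$-dimensional representation of $D$ extending $\iota$, then the regular
representation becomes $\phi^{\oplus n}$ under $\iota$. Therefore
$\phi^*b_{i,v}=r_{i,v}(\iota\xi_i)$. We claim that
\begin{equation}\label{eq:class}
[\beta_{i,a}]_v=2\,r_{i,v}(\iota_a\xi_i)\qquad(v=\infty,p).
\end{equation}

For $v=\infty$, conjugate $\phi_a$ so that $*$ becomes the conjugate transpose.
Then \eqref{eq:class} is the definition of $b_{i,\infty}$.

For $v=p$, put $\phi_a'(g)=\phi_a(g^*)^t$. This is a representation extending
$\iota_ac$, and $\phi_a(gxg^*)=\phi_a(g)\phi_a(x)\phi'_a(g)^t$. As $N$ is highly
divisible by $p$, we may assume that $\phi_a(\DD)$, $\phi_a(\Gamma)$ and
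$\phi'_a(\Gamma)$ lie in $\cB$. We pull back by the equivariant map
$\cB\times\cB\to\cB$, $(X,Y)\mapsto XY^t$, and use \eqref{eq:prim}. This gives
\[
[\beta_{i,a}]_p=r_{i,p}(\iota_a\xi_i)+(-1)^{i-1}r_{i,p}(\iota_ac\,\xi_i).
\]
Since $c$ acts on $U_i$ by $(-1)^{i-1}$, we obtain \eqref{eq:class}.

Write $\xi_i=\sum_b\xi_{i,b}\,x_{i,b}$ with $\xi_{i,b}\in H^{2i-1}(\Gamma,\Q)$.
These classes have odd degree, so \eqref{eq:class} gives
\[
[\beta_{i,1}]_v\cup\dots\cup[\beta_{i,d_i}]_v
=2^{d_i}R_{i,v}(L)\cdot\xi_{i,1}\cup\dots\cup\xi_{i,d_i}.
\]
The value on $z$ of the cup product of all the $\xi_{i,b}$ is a rational number
which does not depend on $v$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:borel}}

In Proposition \ref{prop:euler}, only the factor with $\theta=1$ and $i=1$ has a
pole at $s=n$. By \S\ref{ss:Lp}, all the other factors converge $p$-adically along
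$s=n-\kappa_\nu$. So only $\theta=1$ contributes to either residue, and
\[
\Res_{s=n}\zeta_A(s)=B_4\prod_{i=1}^nL^{(p)}(\chi^{i-1},i),\qquad
\lim_\nu\bigl(-\kappa_\nu\zeta_A(n-\kappa_\nu)\bigr)
=B_4\prod_{i=1}^n\cL_p(\chi^{i-1},i).
\]
Here $B_4=B_1\prod_i\prod_{v\mid N,\,v\nmid p}(1-\chi^{i-1}(v)N(v)^{-i})$ is a
non-zero rational number. Theorem \ref{thm:res} and Proposition \ref{prop:vol} now
give the two equalities with $B=B_2/(eB_4)$. We have $B\neq0$, since the complex
$L$-values are non-zero. Under $(\mathrm N_{n-1})$ we can divide the equalities
for $n$ by those for $n-1$, and this gives \eqref{eq:beil}. \qed

\section{Zeta elements at non-critical integers}

\subsection{Definition of the basis}

We use the following two results of Atsuta. In each, the bases are compatible with
twists and are determined by the stated values.
\begin{itemize}
\item[(A)] \cite[Theorem 1.1]{At}. If $p$ is unramified in $K/\Q$, there are bases
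of $\varepsilon_j\Xi_{K_\infty/k,S}(j)$, for $j\geq1$, which
$\vartheta^j_{L/k,S}$ sends to
$(-1)^{r_k(j-1)}\varepsilon_j\Theta_{L/k,S}(j)^\#$ for all $L$.
\item[(B)] \cite[Theorem 4.6]{At}. With no assumption on ramification, there are
bases of $\varepsilon_{j-1}\Det^{-1}_\Lambda\Delta_{K_\infty,S}(j)$, for $j<0$,
which the canonical trivialization sends to
$\varepsilon_{j-1}\Theta_{L/k,S}(j)$ for all $L$.
\end{itemize}
We extend both families to all $j\in\Z$ by twisting. Using \eqref{eq:dual}, we let
$Z^j$ be the basis with these two components. Theorem \ref{thm:main} (1) and the
uniqueness follow at once.

\subsection{Comparison with $p$-adic $L$-values}

The next proposition follows the method of \cite{PR}.

\begin{prop}\label{prop:defect}
Let $n\geq2$, and let $\psi$ be a character of $\GG_L$ with $\psi(c)=(-1)^{n-1}$
and $\cR_n(\psi)\neq0$. Put
\[
w_n(\psi)=\frac{\cL_p(\psi,n)}{L^{(p)}(\psi,n)\,\cR_n(\psi)}.
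\]
Then $\psi^{-1}(u^n_L)=w_n(\psi)$. If $p$ is unramified in $K/\Q$, then also
$\psi(u_L^{1-n})=w_n(\psi)$.
\end{prop}

\begin{proof}
Twisting by $\pm\kappa_\nu$ and then specializing at $\psi$ amounts to
specializing at characters $\psi_\nu$ of $\Gal(K_\infty/k)$ which converge to
$\psi$. If $g\in\Lambda$ satisfies $\psi(g)\neq0$ and $a\in\Lambda[1/g]$, then
$\psi_\nu(a)\to\psi(a)$. Let $E_p(\psi,s)$ be the product of
$1-\psi(v)N(v)^{-s}$ over $v\mid p$, and let $E'(\psi,s)$ be the product over the
other finite places in $S$.

\emph{The case $j=n$.} Since $\cR_n(\psi)\neq0$, the perfect complex
$\Delta_{K_\infty,S}(n)$ is acyclic at $\psi$. Hence it is acyclic over some
$\Lambda[1/g]$ with $\psi(g)\neq0$. The canonical trivialization sends our basis
to some $a\in\Lambda[1/g]$. By (B),
\[
\psi(a)=\lim_\nu L_S(\psi,n-\kappa_\nu)=E'(\psi,n)\cL_p(\psi,n).
\]
At $\psi$ the canonical trivialization is induced by $\rho_p$, while
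$\vartheta^n_{L/k,S}$ is induced by $\rho_\infty$ and the involution $\#$. Thus
$\psi^{-1}(\vartheta^n_{L/k,S}(Z^n))=\psi(a)/\cR_n(\psi)$. Dividing by
$L_S(\psi,n)$ gives the claim.

\emph{The case $j_0=1-n$.} Put $r=r_k$. Choose embeddings
$\iota_1,\dots,\iota_r$ of $K_\infty$ which lift those of $k$ and agree on
$\mu_{p^\infty}$. We twist by the corresponding generator of $\Z_p(1)$, so that the
bases $(e^j_{\iota_b})_b$ of $X_{K_\infty}(j)$ are compatible with twists.

At $\psi$, the Iwasawa cohomology complex of $\Z_p(n)$ has cohomology only in
degree one, of dimension $r$. So over some $\Lambda[1/g]$ with $\psi(g)\neq0$ it is
a free module placed in degree one, with a basis $x_1,\dots,x_r$ of Iwasawa
cohomology classes. There we can write
\[
Z^{j_0}=a\cdot(x_1\wedge\dots\wedge x_r)\otimes
(\wedge_be^{-j_0}_{\iota_b})^*,\qquad a\in\Lambda[1/g].
\]
Let $j$ be $j_0$, or $j_\nu=j_0+\kappa_\nu$ with $\nu$ large. Let $a(j)$ be the
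corresponding specialization of $a$, and let
$x_{b,j}\in H^1(G_{L,S},\Q_p(1-j))$ be the twist of $x_b$. Let $W(j)$ be $a(j)$
times the determinant of the $\psi$-components of the elements
$\per_j(\ell_j(x_{b,j}))$, taken in the basis $(e^{-j}_{\iota_b})_b$. Put
$\epsilon=(-1)^{r(j_0-1)}$. By (A) and the definition of $\cR_n(\psi)$,
\begin{equation}\label{eq:W}
W(j_\nu)=\epsilon L_S(\psi^{-1},j_\nu),\qquad
W(j_0)=\cR_n(\psi)\,\psi(\vartheta^{j_0}_{L/k,S}(Z^{j_0})).
\end{equation}

The completions of $K_\infty$ above $p$ are abelian over $\Q_p$. So the
restriction of $\mathrm{Ind}_k^\Q\psi^{-1}$ to $G_{\Q_p}$ is a sum of $r$
characters of finite order. Write the Artin conductor of this induced
representation as $p^fN'$ with $p\nmid N'$, and put
\[
Y(j)=\Gamma^*(j)^r(2\pi\sqrt{-1})^{-rj}p^{fj}\,
\frac{E_p(\psi,1-j)}{E_p(\psi^{-1},j)}\neq0.
\]
By Shapiro's lemma and Theorem \ref{thm:PR}, applied to these $r$ characters,
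\begin{equation}\label{eq:cont}
Y(j_\nu)W(j_\nu)\to Y(j_0)W(j_0).
\end{equation}
The complex functional equation gives a constant $C_\psi$ such that
\begin{equation}\label{eq:FE}
Y(j)L_S^*(\psi^{-1},j)=C_\psi N'^{-j}E'(\psi^{-1},j)\,L^{(p)}(\psi,1-j)
\end{equation}
for all $j\neq0,1$ with $j\equiv j_0\pmod 2$. Here we use that $\Gamma^*(j)$ is the
leading coefficient of the gamma function at $j$. Since
$1-j_\nu=n-\kappa_\nu$, we deduce from \eqref{eq:W}, \eqref{eq:cont} and
\eqref{eq:FE} that
\[
Y(j_0)W(j_0)=\epsilon\,C_\psi N'^{-j_0}E'(\psi^{-1},j_0)\,\cL_p(\psi,n).
\]
Dividing by \eqref{eq:FE} for $j=j_0$, we find
$W(j_0)=\epsilon L^*_S(\psi^{-1},j_0)\cL_p(\psi,n)/L^{(p)}(\psi,n)$. The claim now
follows from the second equality in \eqref{eq:W}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

It remains to prove (2) and (3). Let $F$ and $\chi$ be attached to $L$ as in
Theorem \ref{thm:borel}. The product of the $L(\psi,s)$ with $\psi(c)=(-1)^{n-1}$
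is the $L$-function of $\chi^{n-1}$ over $F$. The same then holds for the values
$\cL_p$. By $(\mathrm N_n)$ and \eqref{eq:normR}, all the $\cR_n(\psi)$ are
non-zero, and \eqref{eq:beil} says precisely that
\begin{equation}\label{eq:prodw}
\prod_{\psi(c)=(-1)^{n-1}}w_n(\psi)=1.
\end{equation}
Together with (1) and Proposition \ref{prop:defect}, this proves (2).

Let $k'\subset L$ be a totally imaginary quadratic extension of $k$, with
character $\chi'$. Then $\GG_L=\Gal(F/k)\times\langle c\rangle$. The characters in
\eqref{eq:prodw} are the $\chi'^{\,n-1}\theta$, where $\theta$ is a character of
$\Gal(F/k)$. For each field $k\subset F'\subset F$, the CM-field $k'F'$ satisfies
$(\mathrm N_n)$. Applying \eqref{eq:prodw} to these fields, we see that the product
of $w_n(\chi'^{\,n-1}\theta)$ over any cyclic group of characters $\theta$ is $1$.
By M\"obius inversion, so is the product over its generators. These sets give the
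Galois orbits, which are stable under inversion. This proves (3).

The assertions about the $\varepsilon_{j-1}$-components use only (B), Theorem
\ref{thm:borel} and the case $j=n$ of Proposition \ref{prop:defect}. None of these
requires $p$ to be unramified. \qed

\begin{proof}[Proof of Corollary \ref{cor:TNC}]
The $p$-part of the equivariant conjecture at $s=j$ asserts that
$\vartheta^j_{L/k,S}$ maps $\Xi_{L/k,S}(j)$ onto
$\Z_p[\GG_L]\cdot\Theta^*_{L/k,S}(j)^\#$. So (ii) follows from Theorem
\ref{thm:main} (3) with $K=L$. For (i), we take $k$ to be the maximal real subfield
of $L$ and restrict scalars to $\Z_p$.
\end{proof}

\section{An example with $p=3$}\label{s:example}

In some cases, a single zeta value verifies $(\mathrm N_n)$ for all $n$.

\begin{prop}
Let $p=3$, and let $k$ be a totally real field unramified at $3$ such that
$3\zeta_k(-1)\in\Z_3^\times$. Put $K=k(\sqrt{-1})$ and
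$L=k(\sqrt{-3})\in\Omega(K_\infty/k)$. Then $L$ satisfies $(\mathrm N_n)$ for all
$n$, and $u^j_L=1$ for all $j\neq0,1$.
\end{prop}

\begin{proof}
The character $\chi$ of $L/k$ is the Teichm\"uller character. So
$\cL_p(\chi^{i-1},i)$ is the value (the residue, if $i=1$) at $s=i$ of the
$3$-adic zeta function $\zeta_{k,3}(s)$. By \cite{DR}, we have
\[
(4^{1-s}-1)\zeta_{k,3}(s)=g(4^{1-s}-1)
\]
for some $g\in\Z_3[[T]]$. The assumption says that the value at $s=-1$ is a unit.
Hence $g$ is a unit, and no $\cL_p(\chi^{i-1},i)$ vanishes. By Theorem
\ref{thm:borel}, no $R_{i,p}(L)$ vanishes. Now we apply Theorem \ref{thm:main} (3).
\end{proof}

For instance, the totally real cubic field $k$ of discriminant $148$ is not Galois
over $\Q$, and has $\zeta_k(-1)=-1/3$. For this field, the $3$-adic zeta element
interpolates the leading terms of $\zeta_k(s)$ and of $L(\chi,s)$ at every integer
other than $0$ and $1$, unconditionally.

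\end{document}
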